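\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
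\DeclareMathOperator{\Eis}{Eis}

\begin{document}

\title{Siegel modular forms of degree two and arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F46, 11F55, 13D02}

\keywords{Siegel modular forms, Rings of modular forms, Free module theorem, Syzygies}

\begin{abstract}
We determine the ring of Siegel modular forms for every finite-index subgroup of $\mathrm{Sp}_4(\mathbb{Z})$ as a module over Igusa's polynomial ring. It is the direct sum of a free module and of shifted copies of three explicit modules of ranks $3$, $3$, $4$. The shifts of the last module record the vanishing of central $L$-values of newforms of weight two. It follows that all of these rings are generated in weights at most $35$ with relations in weights at most $70$, both bounds being sharp. We show that only finitely many of them are Cohen--Macaulay. We also prove that, for any lattice of signature $(n,2)$ with $n \ge 3$, finitely many modules over one polynomial ring account for the rings of orthogonal modular forms of all levels.
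\end{abstract}

\maketitle

\section{Introduction}

The structure of the ring $M_*(\Gamma)$ of Siegel modular forms of degree two is known for only a few subgroups $\Gamma \le \Sp_4(\ZZ)$. Igusa \cite{I62} proved that the forms of even weight and level one make up a polynomial ring
$$R = \CC[\phi_4, \phi_6, \chi_{10}, \chi_{12}],$$
and that one further generator, of weight $35$, is needed in odd weight. Aoki and Ibukiyama \cite{AI} treated the groups $\Gamma_0^{(2)}(N)$ with $N \le 4$. Wang and Williams \cite{WW} reached $N = 5$ by means of meromorphic theta lifts; there the ring already has eighteen generators. These arguments rest on special modular forms that are available in small level.

In degree one there is a structure theorem which holds in all levels: the modular forms for any finite-index subgroup of $\SL_2(\ZZ)$ are a free module over the ring of level one. This is a case of the \emph{free module theorem} of Marks and Mason \cite{MM}; see also \cite{CF, LWZ}. Voight and Zureick-Brown \cite{VZ} proved that $M_*(\Gamma_0(N))$ is generated in weights at most $6$, with relations in weights at most $12$. Eichler \cite{E} asked whether rings of modular forms in several variables are also free over a polynomial subring, that is, Cohen--Macaulay. They need not be. Freitag \cite{F} gave counterexamples among Hilbert modular groups, and in degree two the property fails for the principal congruence subgroups $\Gamma(N)$ with $N \ge 6$; see Tsuyumine \cite{T}.

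In this paper we find the statement that replaces the free module theorem in degree two. Make $\CC[t^2]$ into an $R$-module by sending a form of weight $k$ to its constant term times $t^k$, and consider the syzygy modules
$$E = \Syz_2(\CC), \qquad E' = \Syz_3(\CC), \qquad Q = \Syz_2(\CC[t^2]).$$
We prove in Theorem \ref{th:main} that for \emph{every} finite-index subgroup $\Gamma \le \Sp_4(\ZZ)$,
$$M_*(\Gamma) \cong \bigoplus_{k=0}^{35} R(-k)^{a_k} \oplus \bigoplus_{k=1}^{3} \big(E(-k) \oplus E'(k-3)\big)^{h_k} \oplus \big(Q(-1) \oplus Q(-4)\big)^{r} \oplus \big(Q(-2) \oplus Q(-3)\big)^{b-r},$$
with $a_k = a_{35-k}$. Here $h_k$ is the dimension of $H^1$ of the sheaf of weight $k$ forms on the Satake compactification, and $b$ is a weighted sum of the genera of the modular curves attached to the zero-dimensional cusps. In particular $M_*(\Gamma)$ is always generated in weights at most $35$, with relations in weights at most $70$ (Corollary \ref{cor:35}). The extreme case is therefore the one found by Igusa.

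The number $r$ is arithmetic. In Theorem \ref{th:r} we express it as a sum over the newforms of weight two whose central $L$-value is nonzero. All three modules $E$, $E'$, $Q$ do occur (Proposition \ref{prop:occur}), and $Q$ occurs for all but finitely many $\Gamma$. So the answer to Eichler's question is positive for only finitely many subgroups of $\Sp_4(\ZZ)$ of finite index (Theorem \ref{th:eichler}). Finally, Theorem \ref{th:orth} shows that a finite list of modules also suffices for the orthogonal modular forms of all levels attached to any lattice of signature $(n,2)$, $n \ge 3$, over a suitably chosen polynomial ring. These are theorems about module structure. They bound the weights of the ring relations without writing the relations down, and we do not obtain closed formulas for the $h_k$.

The proof recovers a module, up to free summands, from its truncated dual complex. This principle goes back to Horrocks \cite{Ho}, and our algebraic model is Goto's theorem \cite{G} that maximal Buchsbaum modules over a regular local ring are sums of syzygies of the residue field. The dual complex of $M_*(\Gamma)$ is controlled by the cusps and by cohomology in weights $1$, $2$, $3$, and it splits because Igusa's generators have weight at least $4$. Vanishing theorems were used to bound the weights of generators in level two by Cl\'ery, van der Geer and Grushevsky \cite{CGG}. The computation of $r$ adapts Harder's method for Eisenstein cohomology \cite{Hd}. Central $L$-values enter the structure of rings of elliptic modular forms, in a different way, in work of Borisov and Gunnells \cite{BG}.

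In \S\ref{sec:pre} we collect the duality statements that are needed. In \S\ref{sec:main} we prove the structure theorem, and in \S\ref{sec:mult} we study the multiplicities. Orthogonal groups are treated in \S\ref{sec:orth}.

\section{Duality for rings of modular forms}\label{sec:pre}

\subsection{Modules up to free summands}
In this section $R$ is any polynomial ring over $\CC$ on generators of positive weights $d_0, \dots, d_n$. Modules are graded and finitely generated, maps preserve degrees, and $A(a)_k = A_{k+a}$. The Krull--Schmidt theorem holds for such modules. We put $\Omega_R = R(-\sum d_i)$ and
$$A^\vee = \Hom_R(A, \Omega_R), \qquad K^j(A) = \Ext_R^j(A, \Omega_R)(-n), \qquad T(A) = \tau_{\ge 1} \mathrm{R}\!\Hom_R(A, \Omega_R).$$
Thus the cohomology modules of the complex $T(A)(-n)$ are the $K^j(A)$ with $j \ge 1$.

Any bounded complex $T$ is quasi-isomorphic to a minimal complex $P^\bullet$ of free modules, unique up to isomorphism. We set $\sigma(T) = \coker((P^1)^\vee \to (P^0)^\vee)$. This construction commutes with direct sums and shifts of the grading.

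\begin{lem}\label{lem:stable}
Every module $A$ is the direct sum of $\sigma(T(A))$ and a free module.
\end{lem}
\begin{proof}
Let $F_\bullet$ be a finite free resolution of $A$. Attach a free resolution of $A^\vee = \ker(F_0^\vee \to F_1^\vee)$ to the left of $F_\bullet^\vee$. The resulting complex $P^\bullet$ represents $T(A)$, and $A = \coker((P^1)^\vee \to (P^0)^\vee)$. It is the direct sum of a minimal complex and of trivial complexes $R(a) \xrightarrow{1} R(a)$. Each trivial complex contributes either nothing or a free summand to this cokernel.
\end{proof}

\subsection{Compactifications}
Let $\Gamma$ be a neat subgroup of finite index in $\Sp_4(\ZZ)$, in which case $n = 3$, or in $\mathrm{O}^+(L)$ for a lattice $L$ of signature $(n,2)$ with $n \ge 3$. Modular forms will have integral weight and trivial character. We use the following standard facts \cite{AMRT, Mu}. The Satake--Baily--Borel compactification $X^*$ is a normal projective variety of dimension $n$, with an ample line bundle $\omega$ such that $M_k(\Gamma) = H^0(X^*, \omega^k)$. Its reduced boundary $\partial$ consists of modular curves and zero-dimensional cusps. There is a smooth projective toroidal compactification $\mu : \Xb \to X^*$ whose boundary $D$ has simple normal crossings, and its canonical bundle is $\omega^n(-D)$. (We omit $\mu^*$ from the notation.)

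By the Grauert--Riemenschneider theorem, $R^j\mu_*\cO(-D) = 0$ for $j > 0$. The sheaf $\mathcal{I} = \mu_*\cO(-D)$ is the ideal of $\partial$. Writing $\cR^j = R^j\mu_*\cO_D$, we get
$$\cR^0 = \cO_\partial, \qquad \cR^j = R^j\mu_*\cO_{\Xb} \quad (j \ge 1).$$
Let $\cT^j \subset \cR^j$ be the largest subsheaf with finite support. The Kawamata--Viehweg theorem gives
\begin{equation}\label{eq:KV}
H^j(\Xb, \omega^k) = 0 \quad (j < n,\ k < 0), \qquad\qquad H^j(X^*, \mathcal{I} \otimes \omega^k) = 0 \quad (j > 0,\ k > n).
\end{equation}

\begin{lem}\label{lem:dual}
Suppose that $M = M_*(\Gamma)$ contains $R$ as a graded subring and is finite over it.
\begin{enumerate}
\item[(i)] $K^j(M) = 0$ for $j \ge n$. For $j < n$, the space $K^j(M)_k$ is dual to $H^{n-j}(X^*, \omega^{n-k})$.
\item[(ii)] $K^j(M) = \bigoplus_k H^j(\Xb, \omega^k)$ for $0 \le j \le n-3$. In particular $M^\vee(-n) \cong M$.
\item[(iii)] $K^{n-2}(M)$ consists of the classes in $\bigoplus_k H^{n-2}(\Xb, \omega^k)$ whose image in $\bigoplus_k H^0(\cR^{n-2} \otimes \omega^k)$ lies in $\bigoplus_k H^0(\cT^{n-2} \otimes \omega^k)$.
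\end{enumerate}
\end{lem}
\begin{proof}
The ring $M$ is normal, so it is a reflexive $R$-module and has depth at least two. Its local cohomology is $H^{i+1}_{R_+}(M) = \bigoplus_k H^i(X^*, \omega^k)$ for $i \ge 1$. Part (i) is therefore graded local duality. For the module $S$ of cusp forms and $j < n$, the same argument and Serre duality give
$$K^j(S)_k = H^{n-j}(X^*, \mathcal{I} \otimes \omega^{n-k})^* = H^{n-j}(\Xb, \omega^{n-k}(-D))^* = H^j(\Xb, \omega^k),$$
compatibly with multiplication by $R$. Since $\dim M/S \le 2$, the module $K^j(M/S)$ vanishes for $j < n-1$, and $K^{n-1}(M/S)$ has no nonzero submodule of dimension at most one. This proves (ii) and yields an exact sequence
$$0 \to K^{n-2}(M) \to K^{n-2}(S) \to K^{n-1}(M/S).$$
By reflexivity, $M$ has projective dimension at most $n-3$ at every prime of height at most $n-1$. Hence $\dim K^{n-2}(M) \le 1$, and $K^{n-2}(M)$ is the largest submodule of $K^{n-2}(S)$ of dimension at most one. The map $K^{n-2}(S)_k \to H^0(\cR^{n-2} \otimes \omega^k)$ is bijective for large $k$ by Serre vanishing, so this submodule is the one described in (iii).
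\end{proof}

\section{The ring of Siegel modular forms of arbitrary level}\label{sec:main}

In this section and the next, $n = 3$ and $R$ is Igusa's ring, so $\Omega_R = R(-32)$. The Eisenstein series $\phi_4, \phi_6$ have constant term $1$ and $\chi_{10}, \chi_{12}$ are cusp forms. They act on $\CC[t^2]$, where $\deg t = 1$, as $t^4, t^6, 0, 0$.

If $F_\bullet$ is the minimal resolution of $A$, we write $\Syz_i(A) = \coker(F_{i+1} \to F_i)$. The resolution of $\CC = R/R_+$ is the Koszul complex. The resolution of $\CC[t^2]$ is the tensor product of the Koszul complex on $\chi_{10}, \chi_{12}$ with
$$\begin{pmatrix} \phi_6 & \phi_4^2 \\ -\phi_4 & -\phi_6 \end{pmatrix} : R(-6) \oplus R(-8) \longrightarrow R \oplus R(-2).$$
The modules $E = \Syz_2(\CC)$, $E' = \Syz_3(\CC)$ and $Q = \Syz_2(\CC[t^2])$ therefore have resolutions with the following weights.
\[
\renewcommand\arraystretch{1.3}
\begin{array}{|c|c|c|c|c|}
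\hline
 & \text{rank} & \text{generators} & \text{relations} & \text{second syzygies} \\ \hline
E & 3 & 10, 14, 16, 16, 18, 22 & 20, 22, 26, 28 & 32 \\ \hline
E' & 3 & 20, 22, 26, 28 & 32 & - \\ \hline
Q & 4 & 16, 18, 18, 20, 22, 24 & 28, 30 & - \\ \hline
\end{array}
\]

\begin{lem}\label{lem:three}
The modules $E$, $E'$, $Q$ are indecomposable, and $E^\vee \cong E'$, $(E')^\vee \cong E$, $Q^\vee \cong Q(-2)$. Each has exactly one nonzero $K^j$ with $j \ge 1$, given by
$$K^2(E(-k)) = \CC(k-3), \qquad K^1(E'(k-3)) = \CC(-k), \qquad K^1(Q(k-5)) = t^k\CC[t^2].$$
\end{lem}
\begin{proof}
The modules $\CC$ and $\CC[t^2]$ are Cohen--Macaulay of codimensions $4$ and $3$. The duals of their minimal resolutions are thus minimal resolutions of their canonical modules $\CC$ and $t^2\CC[t^2]$. This gives all the formulas. A free summand of one of the three syzygy modules would put a basis element of $F_i^\vee$ in $\ker(F_i^\vee \to F_{i+1}^\vee)$. But this kernel is the image of $F_{i-1}^\vee$, which lies in $R_+F_i^\vee$. So there are no free summands. Since $\bigoplus_{j \ge 1} K^j$ vanishes only on free modules, and its value is indecomposable in each case, the three modules are indecomposable.
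\end{proof}

Let $\Gamma \le \Sp_4(\ZZ)$ be any subgroup of finite index. By \cite{BMS} it contains $\Gamma(N)$ for some $N \ge 3$. Put $G = \Gamma/\Gamma(N)$. We let $X^*$ and $\Xb$ be the Satake and Igusa compactifications for the neat group $\Gamma(N)$. The group $G$ acts on both, and the isomorphisms of Lemma \ref{lem:dual} are equivariant. We obtain $K^j(M_*(\Gamma))$ by taking $G$-invariants.

\begin{defn}
The zero-dimensional cusps of $\Gamma$ are the $\Gamma$-orbits of primitive Lagrangian sublattices $\Lambda \subset \ZZ^4$. Let $\Gamma_\Lambda$ be the image in $\GL(\Lambda) \cong \GL_2(\ZZ)$ of the stabilizer of $\Lambda$ in $\Gamma$, and let $g_\Lambda$ be the genus of the modular curve of $\Gamma_\Lambda^+ = \Gamma_\Lambda \cap \SL(\Lambda)$. We define
$$b = \sum_{\Lambda \bmod \Gamma} \frac{2 g_\Lambda}{[\Gamma_\Lambda : \Gamma_\Lambda^+]}, \qquad h_k = \dim H^1(X^*, \omega^k)^G, \qquad V_k = H^0(\cT^1 \otimes \omega^k)^G.$$
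\end{defn}

\begin{lem}\label{lem:boundary}
\begin{enumerate}
\item[(i)] $H^1(\partial, \omega^k) = 0$ for $k \ge 3$.
\item[(ii)] $\dim V_k = b$ for every $k \in \ZZ$. There are isomorphisms $t^2 : V_k \to V_{k+2}$ such that $R$ acts on $\bigoplus_k V_k$ through $R \to \CC[t^2]$.
\end{enumerate}
\end{lem}
\begin{proof}
We recall the boundary of Igusa's compactification \cite{I67, Y}. Each component of $D$ is an elliptic modular surface $f_i : D_i \to C_i$ over a copy of the modular curve $X(N)$, and $\nu : \coprod C_i \to \partial$ is the normalization. The double curves are projective lines, which $\mu$ contracts to zero-dimensional cusps. The fan at such a cusp $x$ is the cone over the Farey tessellation. Hence the dual complex $\Delta_x$ of $D$ along $\mu^{-1}(x)$ is the Farey triangulation of the compact surface $X(N)$, and the stabilizer of $x$ acts on it through $\GL_2(\ZZ)$.

Apply $R\mu_*$ to the resolution
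$$0 \to \cO_D \to \bigoplus \cO_{D_i} \to \bigoplus \cO_{D_i \cap D_j} \to \bigoplus \cO_{D_i \cap D_j \cap D_l} \to 0.$$
The bottom row of the resulting spectral sequence is
$$\bigoplus_i \nu_*\cO_{C_i} \to \bigoplus_x C^1(\Delta_x, \CC) \to \bigoplus_x C^2(\Delta_x, \CC).$$
Here the first map is evaluation at the cusps, which is surjective onto $\bigoplus_x C^0(\Delta_x, \CC)$, followed by the simplicial coboundary. The only other nonzero term is $\bigoplus \nu_* R^1f_{i*}\cO_{D_i}$. In particular $\cO_\partial$ contains $\bigoplus \nu_*\cO_{C_i}(-\text{cusps})$ with finite colength. Since $\omega^2(-\text{cusps})$ is the canonical bundle of $C_i$, this proves (i). We also get an exact sequence
$$0 \to \bigoplus_x H^1(\Delta_x, \CC) \to \cR^1 \to \bigoplus_i \nu_* R^1f_{i*}\cO_{D_i},$$
whose last map is an isomorphism away from the zero-dimensional cusps. The sheaves $R^1f_{i*}\cO_{D_i}$ are line bundles. Therefore $\cT^1 = \bigoplus_x H^1(\Delta_x, \CC)$, and the stalk at $x$ is killed by the maximal ideal of $x$.

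The stabilizer of $x$ in $\Sp_4(\ZZ)$ acts on the fibre of $\omega$ by the determinant of $\GL_2(\ZZ)$. So the constant term trivializes $\omega^2$ at all zero-dimensional cusps, equivariantly under $\Sp_4(\ZZ)$. This defines $t^2$ and shows that $R$ acts as claimed. Moreover,
$$V_k \cong \bigoplus_{\Lambda \bmod \Gamma} \big( H^1(X(N), \CC) \otimes {\det}^k \big)^{\Gamma_\Lambda}.$$
The invariants under $\Gamma_\Lambda^+$ have dimension $2g_\Lambda$. An element of $\Gamma_\Lambda$ of determinant $-1$, if there is one, acts on them by an involution which exchanges $H^{1,0}$ and $H^{0,1}$. Both of its eigenspaces then have dimension $g_\Lambda$. Hence $\dim V_k = b$.
\end{proof}

Write $K^j = K^j(M_*(\Gamma))$. Lemma \ref{lem:dual}(iii) and the Leray spectral sequence give an exact sequence
\begin{equation}\label{eq:leray}
0 \to H^1(X^*, \omega^k)^G \to K^1_k \to V_k \to H^2(X^*, \omega^k)^G.
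\end{equation}
Let $W_k \subset V_k$ be the image of $K^1_k$, and put $w_k = \dim W_k$.

\begin{lem}\label{lem:K}
We have $h_k = 0$ unless $1 \le k \le 3$. As $R$-modules, $K^2 \cong \bigoplus_{k=1}^3 \CC(k-3)^{h_k}$ and
$$K^1 \cong \bigoplus_{k=1}^3 \CC(-k)^{h_k} \oplus (t\,\CC[t^2])^{w_1} \oplus (t^2\CC[t^2])^{w_2} \oplus (t^3\CC[t^2])^{b-w_1} \oplus (t^4\CC[t^2])^{b-w_2}.$$
\end{lem}
\begin{proof}
The group $\Gamma(N)$ has finite abelianization and surjects onto $\pi_1(\Xb)$, so $H^1(\Xb, \cO) = 0$. Together with \eqref{eq:KV}, this shows that $K^1_k = 0$ and $h_k = 0$ for $k \le 0$. For $k \ge 4$ we have $h_k = 0$ by \eqref{eq:KV} and Lemma \ref{lem:boundary}(i). By Lemma \ref{lem:dual}(i), $K^2$ is concentrated in degrees $0, 1, 2$. It is killed by $R_+$, which begins in weight $4$. This gives the formula for $K^2$.

The last term of \eqref{eq:leray} is dual to $K^1_{3-k}$, so it vanishes for $k \ge 3$. Thus $W_k = 0$ for $k \le 0$ and $W_k = V_k$ for $k \ge 3$. By Lemma \ref{lem:boundary}(ii), $W = \bigoplus W_k$ is a free $\CC[t^2]$-module with $w_1$, $w_2$, $b - w_1$, $b - w_2$ generators in degrees $1, 2, 3, 4$. The kernel of $K^1 \to W$ lives in degrees $1, 2, 3$, whereas $R_+K^1$ lives in degrees at least $5$. So the kernel is killed by $R_+$, and any graded vector space complement to it is a submodule isomorphic to $W$.
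\end{proof}

\begin{thm}\label{th:main}
Let $\Gamma \le \Sp_4(\ZZ)$ be a subgroup of finite index, and put $r = w_1$. Then $w_2 = b - r$, and there is an isomorphism of graded $R$-modules
$$M_*(\Gamma) \cong \bigoplus_{k=0}^{35} R(-k)^{a_k} \oplus \bigoplus_{k=1}^{3} \big(E(-k) \oplus E'(k-3)\big)^{h_k} \oplus \big(Q(-1) \oplus Q(-4)\big)^{r} \oplus \big(Q(-2) \oplus Q(-3)\big)^{b-r},$$
where $a_k = a_{35-k}$. All multiplicities are uniquely determined by the module.
\end{thm}
\begin{proof}
Let $M = M_*(\Gamma)$. The complex $T(M)(-3)$ has only the two cohomology modules $K^1$ and $K^2$, so it is determined by a class in $\Ext^2_R(K^2, K^1)_0$. The self-duality of the Koszul complex gives
$$\Ext_R^2(\CC(-u), K^1)_0 \cong \Tor_2^R(\CC, K^1)_{u+32}.$$
The summands $\CC(-u)$ of $K^2$ have $u \ge 0$. On the other hand, Lemma \ref{lem:K} and the table above show that $\Tor_2^R(\CC, K^1)$ lives in degrees at most $\max(22+3,\, 24+4) = 28$. Hence the class is zero, and $T(M)(-3) \cong K^1[-1] \oplus K^2[-2]$.

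Comparing Lemmas \ref{lem:three} and \ref{lem:K}, we find that $T(M) \cong T(A)$ for
$$A = \bigoplus_{k=1}^{3} \big(E(-k) \oplus E'(k-3)\big)^{h_k} \oplus Q(-4)^{w_1} \oplus Q(-3)^{w_2} \oplus Q(-2)^{b-w_1} \oplus Q(-1)^{b-w_2}.$$
As $A$ has no free summand, Lemma \ref{lem:stable} shows that $M \cong A \oplus \bigoplus_k R(-k)^{a_k}$ for some integers $a_k$. The multiplicities are unique by the Krull--Schmidt theorem.

By Lemma \ref{lem:dual}(ii), the operation $(\,\cdot\,)^\vee(-3)$ preserves $M$. It exchanges $R(-k)$ with $R(k-35)$, exchanges $E(-k)$ with $E'(k-3)$, and exchanges $Q(-k)$ with $Q(k-5)$. Therefore $a_k = a_{35-k}$ and $w_1 + w_2 = b$. Since there are no modular forms of negative weight, $a_k = 0$ unless $0 \le k \le 35$.
\end{proof}

\begin{cor}\label{cor:35}
For every finite-index subgroup $\Gamma \le \Sp_4(\ZZ)$, the algebra $M_*(\Gamma)$ is generated in weights at most $35$, and the ideal of relations among a minimal set of generators is generated in weights at most $70$. Both bounds are attained by $\Gamma = \Sp_4(\ZZ)$.
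\end{cor}
\begin{proof}
By Theorem \ref{th:main} and the table, the $R$-module $M_*(\Gamma)$ has generators $1, F_1, \dots, F_m$ of weights at most $35$, with linear relations of weights at most $34$. As an algebra it is generated by the $F_i$ and the four generators of $R$. The linear relations, together with those expressing each product $F_iF_j$ as an $R$-linear combination of $1, F_1, \dots, F_m$, give a presentation. Eliminating a redundant generator replaces the ideal of relations by its image under a graded surjection, which preserves the bound $70$. Sharpness is Igusa's theorem.
\end{proof}

\begin{rem}
By the symmetry of the $a_k$, the module $M_*(\Gamma)$ is determined by $b$, $r$, $h_1$, $h_2$, $h_3$ and the dimensions of $M_k(\Gamma)$ for $k \le 17$. It is free if and only if $b = h_1 = h_2 = h_3 = 0$. Its minimal second syzygies have weights $33$, $34$, $35$, with multiplicities $h_1$, $h_2$, $h_3$.
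\end{rem}

\begin{rem}
Let $\rho$ be a representation of $\Sp_4(\ZZ)$ with finite image. The module of $\rho$-valued modular forms of scalar weight is a direct summand of a sum of copies of some $M_*(\Gamma(N))$. It is therefore also a direct sum of copies of the $46$ graded modules in Theorem \ref{th:main}. The same holds for modular forms with character.
\end{rem}

\section{The multiplicities of the non-free summands}\label{sec:mult}

\subsection{Central $L$-values}
Let $\Pi$ be the set of unitary cuspidal automorphic representations $\pi$ of $\GL_2(\mathbb{A}_{\mathbb{Q}})$ attached to newforms of weight two, of any level and character. Let $I_v(\pi, s)$ be the representation of $\Sp_4(\mathbb{Q}_v)$ obtained from $\pi_v \otimes |\det|^s$ by normalized induction from the Siegel parabolic. Since $\pi_v$ is tempered, the standard intertwining operator $M_v(s) : I_v(\pi, s) \to I_v(\widetilde{\pi}, -s)$ is holomorphic at $s = 1/2$. Its image there is the Langlands quotient $J_v(\pi)$. We write $\chi_\pi$ for the central character of $\pi$, and $\widehat{\Gamma}$ for the closure of $\Gamma$ in $\Sp_4(\widehat{\ZZ})$.

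\begin{thm}\label{th:r}
The multiplicity $r$ in Theorem \ref{th:main} is
$$r = \sum_{\substack{\pi \in \Pi,\ \chi_\pi = 1 \\ L(1/2, \pi) \ne 0}} \dim \Big( \bigotimes_{p < \infty} J_p(\pi) \Big)^{\widehat{\Gamma}}.$$
\end{thm}
\begin{proof}
Call the right side $r'$. Since $w_1 + w_2 = b$, it is enough to prove $w_1 \ge r'$ and $w_2 \ge b - r'$. We will construct the required classes from Eisenstein series.

\emph{Constant terms of Dolbeault classes.} Let $\xi$ be a $\overline{\partial}$-closed $(0,1)$-form of weight $k$ for $\Gamma$ on $\mathbb{H}_2$ whose coefficients are automorphic forms. The Dolbeault complex of slowly increasing forms computes the cohomology of $\omega^k$ on $\Xb$ \cite[\S 2]{Ha}. So $\xi$ defines a class $[\xi] \in H^1(\Xb, \omega^k)^G$, which restricts to its Dolbeault class on $\Xb \setminus D$.

Suppose that the constant terms of $\xi$ along the Klingen parabolics vanish. We claim that $[\xi] \in K^1_k$. Take coordinates $Z = \left(\begin{smallmatrix} \tau & z \\ z & w \end{smallmatrix}\right)$ in which a given boundary curve is $w = i\infty$, and fix $\tau$. In the resulting surface, $dz \wedge dw$ has a logarithmic pole along the elliptic curve $\mathcal{E}_\tau \subset D$. The orbits of the unipotent radical give circle bundles $\Sigma$ over $\mathcal{E}_\tau$. By Stokes' theorem, $\int_\Sigma \xi \wedge dz \wedge dw$ is unchanged if $\xi$ is replaced by a representative $\xi'$ of $[\xi]$ which is smooth on $\Xb$. Shrinking $\Sigma$ shows that it is a nonzero constant times $\int_{\mathcal{E}_\tau} \xi' \wedge dz$. The integral over $\Sigma$ depends only on the Klingen constant term of $\xi$, so it is zero. Thus $[\xi]$ vanishes in every $H^1(\mathcal{E}_\tau, \cO)$. These are the fibres of $\cR^1$ along the open boundary curves, so the claim follows from Lemma \ref{lem:dual}(iii).

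Next move a cusp $\Lambda$ to the standard one by an element of $\Sp_4(\ZZ)$, and average $\xi$ over $\mathrm{Re}\, Z$. The result is the $(0,1)$-part of a unique closed $1$-form $\xi_\Lambda$ on the cone $\mathcal{P}$ of positive-definite matrices $Y = \mathrm{Im}\, Z$. This form transforms under $\Gamma_\Lambda$ by $\det^k$, so we obtain a class
$$c(\xi) = ([\xi_\Lambda])_\Lambda \in \bigoplus_{\Lambda \bmod \Gamma} H^1(\Gamma_\Lambda, {\det}^k).$$
Suppose that $[\xi]$ maps to zero in $V_k$. Then $\xi$ is $\overline{\partial}$-exact over a neighbourhood of each zero-dimensional cusp. By averaging, $\xi_\Lambda$ has an equivariant primitive on the set $\{Y : v^T Y v > C \text{ for all } 0 \ne v \in \ZZ^2\}$ when $C$ is large. This set is convex, so $c(\xi) = 0$. Consequently $w_k$ is at least the dimension of the space of classes $c(\xi)$ obtained in this way.

\emph{Eisenstein series.} In the compact picture, the space
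$$V = \bigoplus_{\pi \in \Pi} \Big( \bigotimes_{p < \infty} I_p(\pi, s) \Big)^{\widehat{\Gamma}}$$
is independent of $s$. For each $k$, decomposing along the cusps and applying the Eichler--Shimura isomorphism identifies $V$ with the space of tuples $\alpha = (\alpha_\Lambda)$ of harmonic cuspidal $1$-forms on $\mathbb{H} = \mathcal{P}/\mathbb{R}_{>0}$ that transform under $\Gamma_\Lambda$ by $\det^k$. In particular $\dim V = b$, and $V$ embeds in the target of $c$.

The representation $I_\infty(s) = I_\infty(\pi, s)$ does not depend on $\pi$. For $\alpha \in V$ and a $\mathrm{U}(2)$-finite vector $\varphi \in I_\infty(s)$, let $\Eis(\alpha \otimes \varphi, s)$ be the Eisenstein series. We use the following facts \cite{MW, Ki}. Its Klingen constant terms are zero. Its Siegel constant term is
$$\alpha \otimes \varphi + A(s)\alpha \otimes M_\infty(s)\varphi,$$
where, for a sufficiently large finite set $S$ of places, $A(s) : V \to V$ is given on the summand of $\pi$ by
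$$\frac{L^S(s, \pi)\, L^S(2s, \chi_\pi)}{L^S(s+1, \pi)\, L^S(2s+1, \chi_\pi)} \bigotimes_{p \in S,\ p < \infty} M_p(s).$$
At $s = 1/2$ the Eisenstein series has at most a simple pole, and a linear combination of residues vanishes if its constant term does. The quotient of $L$-functions has a pole there exactly when $\chi_\pi = 1$ and $L(1/2, \pi) \ne 0$. Hence $A = \mathrm{Res}_{s=1/2} A(s)$ has rank $r'$.

Let $\eta_\alpha$ be the $(0,1)$-part of the pullback of $\alpha$ to $\mathbb{H}_2$, regarded as a form of weight $k$. It is $\overline{\partial}$-closed and invariant under scaling. Its lift to the group is therefore of the shape $\alpha \otimes \varphi_k$ at the point $s = k - 3/2$, where $\varphi_k$ is a tuple of vectors in the $\mathrm{U}(2)$-type of highest weight $(k, k-2)$.

\emph{Weight one.} By Frobenius reciprocity, the $\mathrm{U}(2)$-types of $I_\infty(s)$ are those of highest weight $(a, a')$ with $a - a'$ even and positive. The type $(1,-1)$ is the lowest one and occurs once. Lowest types survive in the Langlands quotient \cite[Chapter XV]{Kn}, so $M_\infty(1/2)$ acts on it by a nonzero scalar. Thus, for any $\beta \in V$, a multiple $\xi$ of $\mathrm{Res}_{s=1/2} \Eis(\beta \otimes \varphi_1, s)$ has constant term $\eta_{A\beta}$. The operator $\overline{\partial}$ is given by the Lie algebra action, so $\overline{\partial}\xi$ again consists of residues. Its constant term is $\overline{\partial}\eta_{A\beta} = 0$, so $\overline{\partial}\xi = 0$. Since $c(\xi) = A\beta$, we get $w_1 \ge r'$.

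\emph{Weight two.} Let $\alpha \in \ker A$. Then $\Eis(\alpha \otimes \varphi, s)$ is holomorphic at $s = 1/2$ for every $\varphi$, and $\varphi \mapsto \Eis(\alpha \otimes \varphi, 1/2)$ commutes with the Lie algebra. Hence $\xi = \Eis(\alpha \otimes \varphi_2, 1/2)$ is $\overline{\partial}$-closed. We have $\xi_\Lambda = \alpha_\Lambda + \alpha'_\Lambda$, where the second term has exponent $s = -1/2$, that is, it is homogeneous of degree $-1$ under scaling of $Y$. It is closed, so Cartan's formula for the Euler vector field gives it an equivariant primitive. Therefore $c(\xi) = \alpha$ and $w_2 \ge b - r'$.
\end{proof}

\begin{prop}\label{prop:occur}
If $N$ is sufficiently divisible, then $h_3$, $r$ and $b - r$ are all positive for $\Gamma(N)$. In particular each of $E$, $E'$, $Q$ occurs, and $M_*(\Gamma(N))$ has depth two.
\end{prop}
\begin{proof}
For $r$ and $b - r = \dim \ker A$, use the newforms of the elliptic curves of conductor $11$ and rank zero, and of conductor $37$ and rank one.

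By Lemma \ref{lem:boundary}(i), $H^1(X^*, \omega^3)$ is the cokernel of $H^0(D, \omega^3) \to H^1(\Xb, \omega^3(-D))$. It is therefore dual to the kernel of $H^2(\Xb, \cO) \to H^2(D, \cO_D)$. A cusp form of weight $\det \otimes \Sym^2$ defines a holomorphic two-form $\theta$ on $\Xb$ whose pullback to each component of $D$ is zero. By strictness of the weight filtration its class vanishes in $H^2(D, \CC)$, so $\overline{\theta}$ lies in the kernel in question. It remains to find one nonzero cusp form of this weight. As in Weissauer's work \cite{We}, we use binary theta series.

Let $\mathfrak{a} = \ZZ e_1 + \ZZ e_2 \subset \CC$ be a lattice with norm form $2x^2 + xy + 3y^2$. Then $\mathrm{O}(\mathfrak{a}) = \{\pm 1\}$ and $\mathfrak{a}/5\mathfrak{a}$ is anisotropic. Define $\psi$ on $\mathfrak{a}^2$ by $\psi(v_1, v_2) = \det g \in \{\pm 1\}$ if $(v_1, v_2) \equiv (ge_1, ge_2) \bmod 5$ for some $g \in \mathrm{O}(\mathfrak{a}/5\mathfrak{a})$, and by $\psi = 0$ otherwise. The series
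$$\sum_{v_1, v_2 \in \mathfrak{a}} \psi(v_1, v_2)\, (v_1^2, v_1v_2, v_2^2)\, e^{2\pi i \left(|v_1|^2\tau + 2\mathrm{Re}(v_1\overline{v}_2)z + |v_2|^2 w\right)}$$
is a modular form of weight $\det \otimes \Sym^2$ for some $\Gamma(N)$. Its coefficient at the Gram matrix of $(e_1, e_2)$ is $2(e_1^2, e_1e_2, e_2^2) \ne 0$. Its translates under $\Sp_4(\ZZ)$ are obtained by applying the Weil representation to $\psi$. The resulting Schwartz functions, like $\psi$, transform by the determinant under $\mathrm{O}(\mathfrak{a} \otimes \ZZ_5) = \mathrm{O}(\mathfrak{a} \otimes \mathbb{Q}_5)$. They vanish on linearly dependent pairs, since such a pair is fixed by a reflection. So the series is a cusp form.
\end{proof}

\subsection{Eichler's question}

\begin{thm}\label{th:eichler}
Only finitely many finite-index subgroups $\Gamma \le \Sp_4(\ZZ)$ have $b = 0$. In particular, $M_*(\Gamma)$ is Cohen--Macaulay for only finitely many $\Gamma$.
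\end{thm}
\begin{proof}
Suppose $b = 0$. Then every $\Gamma_\Lambda^+$ is a congruence subgroup of genus zero. There are finitely many such subgroups of $\mathrm{PSL}_2(\ZZ)$ \cite{De}. So there is an absolute constant $m$ such that $\Gamma_\Lambda$ contains $u^m$ for every unipotent $u \in \SL(\Lambda)$. An element of $\Gamma$ which induces $u^m$ is unipotent, and so each of its $p$-components lies in $H_p = \widehat{\Gamma} \cap \Sp_4(\ZZ_p)$. Let $\Sigma_p \le \SL_2(\ZZ_p)$ be the closed subgroup generated by the $u^m$. It is open and normal, and it is the whole group if $p \nmid m$. By compactness and the density of rational Lagrangians, $H = H_p$ has the following property:
\begin{enumerate}
\item[$(*)$] for every Lagrangian direct summand $\Lambda \subset \ZZ_p^4$, the image in $\GL(\Lambda)$ of the stabilizer of $\Lambda$ in $H$ contains $\Sigma_p$.
\end{enumerate}
We will show that $(*)$ holds for finitely many closed subgroups $H \le \Sp_4(\ZZ_p)$, and only for the whole group if $p \ge 7$ and $p \nmid m$. Since $\widehat{\Gamma} \supset \prod_p H_p$, this bounds the level of $\Gamma$.

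Let $p \ge 7$ with $p \nmid m$, and let $\overline{H}$ be the image of $H$ in $\Sp_4(\FF_p)$. The group $U_\Lambda \cong \Sym^2 \FF_p^2$ of elements which fix a Lagrangian $\Lambda$ pointwise is an irreducible $\SL_2(\FF_p)$-module. So $\overline{H}$ either contains it or meets it trivially. In the second case $\overline{H}$ contains a complement to $U_\Lambda$ in $U_\Lambda \rtimes \SL_2(\FF_p)$. This is conjugate to the standard complement, because $H^1(\SL_2(\FF_p), \Sym^2) = 0$ \cite[Lemma 2.48]{DDT}. A nontrivial unipotent element of the standard complement fixes another Lagrangian pointwise. Hence in both cases $\overline{H}$ contains $U_\Lambda \rtimes \SL_2(\FF_p)$ for some $\Lambda$, and with it a Sylow $p$-subgroup. By Tits' lemma \cite[(1.6)]{Sz}, a proper subgroup with this property stabilizes a line or a Lagrangian. That contradicts $(*)$, applied to a Lagrangian which contains the line or meets the Lagrangian in a line. So $\overline{H} = \Sp_4(\FF_p)$, and for $p \ge 5$ this implies $H = \Sp_4(\ZZ_p)$ \cite{Se}.

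Now let $p$ be arbitrary and let $\mathfrak{h}$ be the Lie algebra of $H$. The same argument, with Whitehead's lemma, shows that $\mathfrak{h}$ contains $\mathfrak{u}_\Lambda \rtimes \mathfrak{sl}_2$ for some $\Lambda$ and does not stabilize $\Lambda$. As an $\mathfrak{sl}_2$-module, the quotient of $\mathfrak{sp}_4$ by this subalgebra is the sum of a trivial module and the opposite nilradical. So $\mathfrak{h}$ contains both nilradicals, which generate $\mathfrak{sp}_4$, and $H$ is open. Condition $(*)$ is closed in the compact space of closed subgroups of $\Sp_4(\ZZ_p)$. Open subgroups are isolated points of that space, since their Frattini subgroups are open. Hence finitely many $H$ satisfy $(*)$.
\end{proof}

\begin{rem}
Let $\Gamma = \Gamma_0^{(2)}(N)$, and let $\Lambda$ be spanned by the first and fourth basis vectors. Then $\Gamma_\Lambda^+$ lies in $\Gamma_0(N)$. So $M_*(\Gamma_0^{(2)}(N))$ can be Cohen--Macaulay only if $X_0(N)$ has genus zero, that is, if $N \le 10$ or $N \in \{12, 13, 16, 18, 25\}$.
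\end{rem}

\section{The ring of orthogonal modular forms of arbitrary level}\label{sec:orth}

Fix a lattice $L$ of signature $(n,2)$ with $n \ge 3$. There is no distinguished polynomial subring in general, so we construct one. By prime avoidance, $M_*(\mathrm{O}^+(L))$ has a homogeneous system of parameters $x, y, z_1, \dots, z_{n-1}$ such that the $z_i$ vanish on the boundary and $y$ vanishes at the zero-dimensional cusps. Then $x$ is nonzero at those cusps, and $y$ does not vanish identically on any boundary curve. Put
$$B_0 = \CC[x,y], \qquad R_0 = B_0[z_1, \dots, z_{n-1}].$$

\begin{defn}
A $B_0$-module $A$ is \emph{$c$-bounded} if it has submodules $A_0 \subset A_1$ such that:
\begin{enumerate}
\item[(i)] $A_0$ is concentrated in degrees in $[-c,c]$;
\item[(ii)] $A_1/A_0$ is killed by $y$, and is free over $\CC[x]$ on generators of degrees in $[-c,c]$;
\item[(iii)] $A/A_1$ embeds in a free $B_0$-module, with quotient concentrated in degrees in $[-c,c]$.
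\end{enumerate}
\end{defn}

\begin{lem}\label{lem:uniform}
There is a constant $c$ such that, for every neat subgroup $\Gamma \le \mathrm{O}^+(L)$ of finite index and every $j \ge 1$, the $R_0$-module $K^j(M_*(\Gamma))$ is killed by each $z_i^c$ and is $c$-bounded over $B_0$.
\end{lem}
\begin{proof}
Throughout the proof, $c$ denotes a constant independent of $\Gamma$ which may be enlarged. Write $D = D_0 \cup D_1$, where $\mu$ contracts the components of $D_0$ to zero-dimensional cusps and the components of $D_1$ dominate boundary curves. After blowing up strata we may assume that $D_1$ is smooth. It then maps to the normalization $\nu : C \to \partial$ of the boundary curves, say by $f : D_1 \to C$.

Over the open modular curve attached to an isotropic plane $J$, the fibres of $f$ are abelian varieties with rational first homology $J \otimes (J^\perp/J)$. Since $\Gamma$ is neat, the monodromy is trivial on $J^\perp/J$ and unipotent at the cusps. By Koll\'ar's theorem \cite[Theorem 2.6]{Ko}, $\mathcal{V}^j = R^jf_*\cO_{D_1}$ is the canonical extension of the Hodge bundle of type $(0,j)$. It is thus a direct sum of copies of $\omega^{-j}$. As $\omega^2$ is the log canonical bundle of $C$, we have $H^0(\mathcal{V}^j \otimes \omega^k) = 0$ for $k < 0$ and $H^1(\mathcal{V}^j \otimes \omega^k) = 0$ for $k \ge n$.

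The sequence $0 \to \cO_{D_0}(-D_1) \to \cO_D \to \cO_{D_1} \to 0$ gives maps $\cR^j \to \nu_*\mathcal{V}^j$ for $j \ge 0$. Because $D_0$ is reduced, their kernels and cokernels are supported at the zero-dimensional cusps and killed by $y$. So $\cT^j$ is killed by $y$. Moreover, $\cR^j/\cT^j$ lies in $\nu_*\mathcal{V}^j$ and contains a copy of $\nu_*\mathcal{V}^j \otimes \omega^{-\deg y}$ with finite colength. Therefore
$$H^0\big((\cR^j/\cT^j) \otimes \omega^k\big) = 0 \quad (k < 0), \qquad\qquad H^1(\cR^j \otimes \omega^k) = 0 \quad (k \ge c).$$
Taking $j = 0$ and using \eqref{eq:KV}, we get $H^i(X^*, \omega^k) = 0$ for $i > 0$ and $k \ge c$. The Leray spectral sequence now gives $H^j(\Xb, \omega^k) = H^0(\cR^j \otimes \omega^k)$ for $j \ge 1$ and $k \ge c$.

Let $A = K^j(M_*(\Gamma))$. Let $\mathcal{F}$ be $\cR^j$, $\cT^j$ or $0$, according as $j \le n-3$, $j = n-2$ or $j \ge n-1$. By Lemma \ref{lem:dual}, \eqref{eq:KV} and the preceding paragraph, $A$ vanishes in degrees below $-c$, and there is a map
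$$A \longrightarrow \bigoplus_k H^0(\mathcal{F} \otimes \omega^k)$$
which is bijective in degrees at least $c$. Let $A_0$ be its kernel. Let $A_1$ be the preimage of the sections of $\mathcal{F}' = \mathcal{F} \cap \cT^j$. Condition (i) is clear. Condition (ii) holds because $y$ kills $\mathcal{F}'$ and $x$ acts invertibly on it. The $B_0$-module $\bigoplus_k H^0((\mathcal{F}/\mathcal{F}') \otimes \omega^k)$ is finitely generated, and has depth two if it is nonzero. It is therefore free, which gives (iii). Finally, $z_i$ kills $\mathcal{F}$, so it maps $A$ into $A_0$ and a bounded power of it kills $A$.
\end{proof}

Choose powers $X$ of $x$ and $Y$ of $y$ whose weights $\alpha$ and $\beta$ exceed $2c$. Put $B = \CC[X,Y]$ and $\mathfrak{m} = (X,Y)$. The next lemma is an elementary splitting argument in the spirit of \cite{G}.

\begin{lem}\label{lem:five}
Let $T$ be a bounded complex of $B_0$-modules whose cohomology modules are $c$-bounded. In the derived category of $B$, it is a direct sum of copies of
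$$B, \qquad \mathfrak{m}, \qquad B/(Y), \qquad \CC, \qquad \mathrm{R}\!\Hom_B(\mathfrak{m}, B),$$
up to shifts of the grading and of the cohomological degree.
\end{lem}
\begin{proof}
Let $A$ be $c$-bounded. Over $B$, the module $A_0$ is a sum of modules $\CC(-u)$ with $|u| \le c$. The module $A_1/A_0$ is a sum of modules $(B/(Y))(-v)$ with $-c \le v \le c + \alpha$. The module $A/A_1$ is the kernel of a surjection from a free module onto a module killed by $\mathfrak{m}$, so it is a sum of free modules and modules $\mathfrak{m}(-u)$ with $|u| \le c$. For every $B$-module $A'$ we have
\begin{equation}\label{eq:ext}
\Ext^1_B(\mathfrak{m}(-u), A')_0 \cong \Ext^2_B(\CC(-u), A')_0 \cong (A'/\mathfrak{m}A')_{u + \alpha + \beta}.
\end{equation}
The non-free modules just listed are generated in degrees at most $c + \max(\alpha, \beta)$. So \eqref{eq:ext} vanishes when $A'$ is one of them and $|u| \le c$. Also $\Ext^1_B((B/(Y))(-v), \CC(-u))_0 = 0$, since $v + \beta > u$. Hence the filtration of $A$ splits over $B$.

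The ring $B$ has global dimension two. By induction on its truncations, $T$ is determined by its cohomology modules $H^q$ and the connecting classes in $\Ext^2_B(H^{q+1}, H^q)_0$. Among the summands found above, only $\CC$ has projective dimension two. By \eqref{eq:ext}, each connecting class is therefore a matrix of scalars, from the summands $\CC(-u)$ of $H^{q+1}$ to the summands $B(-u-\alpha-\beta)$ of $H^q$. No summand is involved in two of these matrices, so they can be brought to diagonal form independently. Each nonzero diagonal entry joins a copy of $\CC$ and a copy of $B$ into a shift of $\mathrm{R}\!\Hom_B(\mathfrak{m}, B)$.
\end{proof}

\begin{thm}\label{th:orth}
Let $L$ be a lattice of signature $(n,2)$ with $n \ge 3$. There are a polynomial subring $R \subset M_*(\mathrm{O}^+(L))$ and finitely generated graded $R$-modules $N_1, \dots, N_s$ such that, for every finite-index subgroup $\Gamma \le \mathrm{O}^+(L)$, the $R$-module $M_*(\Gamma)$ is a finite direct sum of copies of the $N_i$.
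\end{thm}
\begin{proof}
The module $M_*(\Gamma)$ is a direct summand of the corresponding module for a neat normal subgroup of finite index. By the Krull--Schmidt theorem it is enough to treat neat $\Gamma$.

Put $Z_i = z_i^{c(n-1)}$ and $R = B[Z_1, \dots, Z_{n-1}]$, and let $M = M_*(\Gamma)$. Since $\Hom_R(R_0, \Omega_R) \cong \Omega_{R_0}$, the complex $T = T(M)$ formed over $R$ is the restriction of the one formed over $R_0$. Its cohomology lies in degrees $1, \dots, n-1$ and is killed by $z_i^c$. For such a complex, a composite of $n-1$ maps which vanish on cohomology is zero in the derived category. So each $Z_i$ acts as zero on $T$. Taking cones successively, we see that
$$\overline{T} = T \otimes_R^{\mathbf{L}} R/(Z_1, \dots, Z_{n-1})$$
is a direct sum of $2^{n-1}$ shifts of $T$, one of which is $T$ itself.

Now $\overline{T}$ is a complex of $B$-modules on which $R$ acts through $R/(Z_1, \dots, Z_{n-1}) = B$. Its class over $B$ is recovered by restricting along $B \subset R$. By Lemmas \ref{lem:uniform} and \ref{lem:five}, it is a direct sum of complexes $P(u)[i]$. Here $P$ is one of the five complexes of Lemma \ref{lem:five}, with the $Z_i$ acting as zero, and $|i| \le n$. By Lemma \ref{lem:stable}, $M$ is a direct summand of a sum of graded shifts of $R$ and of the finitely many modules $\sigma(P[i])$. So, up to shifts of the grading, its indecomposable summands belong to a finite list independent of $\Gamma$.

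These summands are reflexive. Both $M$ and $M^\vee(-n) \cong M$ vanish in negative degrees, which bounds the shift of each summand from both sides. Hence finitely many graded modules occur.
\end{proof}

\begin{rem}
The proof uses the fact that the boundary has dimension at most one. We do not know whether Theorem \ref{th:orth} has an analogue for Siegel modular forms of degree three or more.
\end{rem}

\end{document}
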